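\documentclass[12pt]{article}
\title{On the fusion rules of a profinite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath, amssymb, theorem}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Rep}{\mathrm{Rep}\,}
\newcommand{\Ind}{\mathrm{Ind}}

\theoremstyle{change}
\theoremheaderfont{\scshape}
\newtheorem{defin}{Definition}[section]
\newtheorem{lemma}[defin]{Lemma}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{theorem}[defin]{Theorem}
\newtheorem{coro}[defin]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{rema}[defin]{Remark}

\newcommand{\prf}{\noindent{\it Proof. }}
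\newcommand{\qed}{\ \hfill $\blacksquare$\medskip}

\begin{document}
\maketitle

\begin{abstract}
We prove that the ordered representation ring $R(G)$ of a compact group determines a
canonical profinite quotient $G/D(G)$. If $D(G)$ is trivial, then $G$ is the only compact
group with its fusion rules, and $\Rep G$ is the only semisimple tensor category with these
fusion rules. This applies to the absolute Galois groups of Hilbertian and of $p$-adic
fields, to the \'etale fundamental groups of hyperbolic curves over number fields, and to
the profinite completions of non-abelian free and surface groups. Thus number fields, and
hyperbolic curves over them, are determined by tensor product multiplicities alone. For a
number field $K$, the automorphism group of the ordered ring $R(G_K)$ is
$\Aut(K)\times\wh{\Z}^\times$.
\end{abstract}


\section{Introduction}
The fusion rules of a compact group $G$ consist of the set $\wh G$ of irreducible
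representations, taken as an abstract set, and the numbers $\dim\Hom(Z,X\otimes Y)$. They
carry the same information as the ordered representation ring $R(G)$. One may ask whether
they determine the group, and whether they determine the tensor category $\Rep G$. For
connected groups the first question has a positive answer, due to McMullen and Handelman
\cite{McM,Ha}, see also \cite{KLV}. The second leads to $q$-deformations and cocycle twists
\cite{KW,TW,MW}. For totally disconnected groups both questions have a negative answer,
already for the dihedral group of order eight \cite{TY}. The fusion rules of a finite group
do not even tell whether it is metabelian \cite{Ma}. The known results for arbitrary compact
groups recover certain invariants of $G$, cf.\ \cite{Zi}: the abelianization, the lattice of
closed normal subgroups, and the center, which M\"uger \cite{Mu} identified with the dual of
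the chain group of Baumg\"artel and Lled\'o \cite{BL}.

In this paper we show that both questions have a positive answer for a large class of
profinite groups, which we call rich (Theorems \ref{th-group} and \ref{th-cat}). For such a
group neither the associativity constraint nor the symmetry is needed in Tannaka
reconstruction. The class contains the main groups of anabelian geometry. As a consequence,
in the theorems of Neukirch--Uchida, Pop and Tamagawa--Mochizuki, an isomorphism of Galois or
fundamental groups can be replaced by an isomorphism of their fusion rules. For fields we
also determine all such isomorphisms (Theorem \ref{th-aut} and Corollary \ref{co-fields}). To
our knowledge it was not known before that a Galois group of a number field, or a non-abelian
free profinite group, is determined by its fusion rules.

The proofs use representations induced from an open normal subgroup $N$ and chosen in general
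position. The tensor product of three of them displays the multiplication table of $G/N$ as a
Latin square. In any category with the same fusion rules, the tensor product of two of them
yields a fiber functor with $|G/N|$ automorphisms. Some ingredients are old. Albert \cite{Al}
showed that a group is determined by its unlabelled Latin square. Objects that absorb a
subcategory, and so define a fiber functor on it, occur in \cite{TY}. Studying a finite
Galois group through its action on abelian extensions is a basic device in Uchida's proof
\cite{Uc}.


\section{Definitions and Preparations}
In what follows $G$ and $H$ are compact groups, and representations are continuous, complex
and finite dimensional. We write $\langle X,Y\rangle_N=\dim\Hom_N(X,Y)$ for a subgroup $N$.
If $N\subset G$ is open and normal, then $\Gamma=G/N$ acts on $\wh N$, and we write
$g\theta$ for this action. With $\Ind=\Ind_N^G$ we have
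\begin{equation}\label{e-ind}
(\Ind\,\theta)|_N\cong\bigoplus_{g\in\Gamma}g\theta,\qquad
(\Ind\,\theta)\otimes Y\cong\Ind(\theta\otimes Y|_N),\qquad \Ind\,g\theta\cong\Ind\,\theta .
\end{equation}
By Clifford theory, the restriction of $X\in\wh G$ to $N$ has the form
$e\bigoplus_{\theta\in O}\theta$ for an integer $e$ and an orbit $O\subset\wh N$. If
$\theta\in\wh N$ has trivial stabilizer in $\Gamma$, then $\Ind\,\theta$ is irreducible.

Whenever $H$ appears, we fix an isomorphism $\phi:R(G)\to R(H)$ of ordered rings and write
$X'=\phi(X)$. It maps $\wh G$ bijectively onto $\wh H$. It commutes with duals, since
$\ol X$ is the only irreducible $Y$ for which $X\otimes Y$ contains the trivial
representation.

\begin{lemma}\label{l-normal}
There is an inclusion preserving bijection $N\mapsto N'$ between the open normal subgroups of
$G$ and those of $H$ such that $\phi$ maps $\wh{G/N}$ onto $\wh{H/N'}$. We have
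$|G/N|=|H/N'|$ and $\C[G/N]'=\C[H/N']$, and for all representations $X,Y$
\[ (X^N)'=(X')^{N'},\qquad \langle X,Y\rangle_N=\langle X',Y'\rangle_{N'} . \]
\end{lemma}

\prf The sets $\wh{G/N}$ are precisely the non-empty finite subsets of $\wh G$ that are
closed under duals and under taking constituents of tensor products, cf.\ \cite{Mu}. This
gives the bijection. By Frobenius--Perron, the dimension is the only ring homomorphism
$R(G/N)\to\mathbb R$ that is positive on irreducibles. So $\phi$ preserves dimensions on
$R(G/N)$, and hence it preserves the regular representation. Finally, $X^N$ is the sum of
the constituents of $X$ lying in $\wh{G/N}$, and
$\langle X,Y\rangle_N=\langle X\otimes\C[G/N],Y\rangle_G$.
\qed

\begin{defin}\label{d-rich}
Let $N\subset G$ be open and normal, and let $F\subset\wh N$ be finite. We call
$\theta\in\wh N$ generic for $F$ if the representations $g\theta\otimes\psi$, for
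$(g,\psi)\in G/N\times F$, are irreducible and pairwise inequivalent. The subgroup $N$ is
rich in $G$ if every finite $F$ admits a generic $\theta$. We let $D(G)$ be the intersection
of all rich subgroups, and we call $G$ a rich group if $D(G)=1$.
\end{defin}

The subgroup $N=G$ is always rich in $G$, and a rich group is profinite. We call
$(\theta_1,\theta_2)$ a {\it generic pair} if the representations
$g\theta_1\otimes h\theta_2$, for $g,h\in G/N$, are irreducible and pairwise inequivalent. A
rich subgroup has generic pairs: take $\theta_1$ generic for $\{1\}$ and $\theta_2$ generic
for the orbit of $\theta_1$.

\begin{defin}
An open subgroup $U\subset G$ is accessible if, for every open normal subgroup $M$ of $G$
contained in $U$, there is $Y\in\wh G$ such that $Y|_M$ is multiplicity free and its
constituents form a $G$-set isomorphic to $G/U$.
\end{defin}

\begin{lemma}\label{l-directed}
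Rich subgroups are accessible, and the intersection of two rich subgroups is rich.
\end{lemma}

\prf Let $N$ be rich, let $M\subset N$ be open and normal in $G$, and let $F\subset\wh M$ be
finite. Choose $\theta\in\wh N$ generic for the set consisting of $1$ and the constituents of
all $\Ind_M^N(\psi_1\otimes\ol{\psi_2})$ with $\psi_1,\psi_2\in F$. For $g,h\in G/N$,
Frobenius reciprocity gives
\begin{equation}\label{e-res}
\langle g\theta\otimes\psi_1,h\theta\otimes\psi_2\rangle_M
=\langle g\theta\otimes\Ind_M^N(\psi_1\otimes\ol{\psi_2}),h\theta\rangle_N
=\delta_{g,h}\,\delta_{\psi_1,\psi_2}.
\end{equation}
Taking $F=\{1\}$ and $Y=\Ind_N^G\theta$, we see that $N$ is accessible.

Now let $M=N_1\cap N_2$ with $N_1,N_2$ rich, and let $1\in F\subset\wh M$. Choose
$\theta_1\in\wh{N_1}$ satisfying (\ref{e-res}) for $F$. Then choose $\theta_2\in\wh{N_2}$
satisfying (\ref{e-res}) for the set of all $(g\theta_1)|_M\otimes\psi$ with $\psi\in F$.
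Put $\theta=\theta_1|_M\otimes\theta_2|_M$. Then $g\theta\otimes\psi$ is irreducible, and its
class determines $gN_1$, $gN_2$ and $\psi$. So $\theta$ is generic for $F$.
\qed

By compactness, every open subgroup containing $D(G)$ therefore contains a rich subgroup,
and $G/D(G)$ is the inverse limit of the groups $G/N$ with $N$ rich.

The fusion rules do not in general show whether a single representation is induced from $N$.
They do so for a generic pair.

\begin{lemma}\label{l-pair}
Let $(\theta_1,\theta_2)$ be a generic pair for $N$, and put $X_i=\Ind\,\theta_i$. Then
$X_i'=\Ind_{N'}^H\vartheta_i$ for some $\vartheta_i\in\wh{N'}$.
\end{lemma}

\prf Put $n=|G/N|$. By (\ref{e-ind}), $X_1\otimes X_2$ is the sum of the $n$ irreducible
representations $Z(g)=\Ind(\theta_1\otimes g\theta_2)$, and
\[ \langle X_i,X_i\rangle_N=n,\qquad \langle Z(g),Z(h)\rangle_N=n\,\delta_{g,h}. \]
By Lemma \ref{l-normal} the same equations hold after applying $\phi$. Note that if
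$T\in\wh H$ satisfies $\langle T,T\rangle_{N'}=n$ and restricts to
$e\bigoplus_{\vartheta\in O}\vartheta$, then $e^2|O|=n$. The stabilizer in $H/N'$ of any
$\vartheta\in O$ then has order $e^2$.

Let $X_i'$ restrict to $e_i\bigoplus_{\vartheta\in O_i}\vartheta$. Then
$X_1'\otimes X_2'$ restricts to $e_1e_2\bigoplus\vartheta_1\otimes\vartheta_2$, summed over
$O_1\times O_2$, and
\[ \langle X_1'\otimes X_2',X_1'\otimes X_2'\rangle_{N'}=n^2=(e_1e_2)^2\,|O_1|\,|O_2| . \]
This forces the products $\vartheta_1\otimes\vartheta_2$ to be irreducible and pairwise
inequivalent. Each of them occurs in exactly one $Z(g)'$, with multiplicity $e_1e_2$. So its
stabilizer has order $e_1^2e_2^2$. But this stabilizer is the intersection of those of
$\vartheta_1$ and $\vartheta_2$, which have orders $e_1^2$ and $e_2^2$. Hence $e_1=e_2=1$,
the stabilizers are trivial, and the claim follows.
\qed

Given an isomorphism $a:G/N\to H/N'$ and a subgroup $U\supset N$, we write $a(U)$ for the
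preimage of $a(U/N)$ in $H$.

\begin{prop}\label{p-latin}
Let $N$ be rich in $G$. Then $N'$ is rich in $H$, and there is an isomorphism
$a:G/N\to H/N'$ such that $\C[G/U]'\cong\C[H/a(U)]$ for every accessible $U\supset N$.
\end{prop}

\prf Put $\Gamma=G/N$, $\Gamma'=H/N'$ and $n=|\Gamma|$. Given a finite subset of $\wh{N'}$,
choose a representation $E$ of $G$ such that $E'|_{N'}=\bigoplus m_\psi\psi$ contains all its
members. Take a generic pair $(\theta_1,\theta_2)$ with $\theta_1$ generic for the
constituents of $E|_N$, and let $X_1,\vartheta_1$ be as in Lemma \ref{l-pair}. Then
$\langle X_1\otimes E,X_1\otimes E\rangle_N=n\langle E,E\rangle_N$. Hence
\[ \langle X_1'\otimes E',X_1'\otimes E'\rangle_{N'}=n\sum m_\psi^2 . \]
Since $X_1'\otimes E'$ restricts to $\bigoplus_{g,\psi}m_\psi\,(g\vartheta_1\otimes\psi)$,
the representation $\vartheta_1$ is generic for the given set. Thus $N'$ is rich.

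For each of the finitely many accessible $U\supset N$, choose $Y_U\in\wh G$ whose restriction
to $N$ is multiplicity free with set of constituents $O_U\cong G/U$. By Lemma
\ref{l-directed}, $U=N$ is among them. Let $F$ be the union of $\{1\}$ and all $O_U$. Choose
$\theta_1$ generic for $F$. Then choose $\theta_2$ generic for the union of $F$ and
$\{g\theta_1\otimes\psi\mid g\in\Gamma,\ \psi\in F\}$. Put $X_i=\Ind\,\theta_i$. For
$Y=Y_U$ and $O=O_U$, the formulas (\ref{e-ind}) give
\begin{equation}\label{e-dec}
\begin{array}{rclrcl}
X_1\otimes X_2&=&\bigoplus_{g\in\Gamma}Z(g), & Z(g)&=&\Ind(\theta_1\otimes g\theta_2),\\[1mm]
X_i\otimes Y&=&\bigoplus_{\psi\in O}W_i(\psi), & W_i(\psi)&=&\Ind(\theta_i\otimes\psi),\\[1mm]
X_1\otimes X_2\otimes Y&=&\bigoplus_{g,\psi}T(g,\psi), &
T(g,\psi)&=&\Ind(\theta_1\otimes g\theta_2\otimes\psi).
\end{array}
\end{equation}
By the choice of the $\theta_i$, the terms in each of these sums are irreducible and pairwise
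inequivalent. Again by (\ref{e-ind}),
\[ Z(g)\otimes Y=\bigoplus_\psi T(g,\psi),\quad
W_1(\psi)\otimes X_2=\bigoplus_g T(g,\psi),\quad
X_1\otimes W_2(\psi)=\bigoplus_g T(g,g\psi). \]
So the action of $\Gamma$ on $O$ can be read off from the fusion rules:
\begin{equation}\label{e-latin}
\psi_1=g\psi_2\quad\Longleftrightarrow\quad
\begin{array}{l} Z(g)\otimes Y,\ \ W_1(\psi_1)\otimes X_2\ \ \mbox{and}\ \
X_1\otimes W_2(\psi_2)\\ \mbox{have a common constituent.}\end{array}
\end{equation}

We turn to $H$. By Lemma \ref{l-pair}, $X_i'=\Ind\,\vartheta_i$. Write
$Y'|_{N'}=e\bigoplus_{\psi\in O'}\psi$. Since
$X_1'\otimes Y'=e\bigoplus_\psi\Ind(\vartheta_1\otimes\psi)$ is multiplicity free, $e=1$.
Then $|O'|=\langle Y',Y'\rangle_{N'}=|O|$. So the decompositions (\ref{e-dec}) hold for $H$
as well, with terms that we denote by $Z^H,W_i^H,T^H$. Each left hand side is multiplicity
free, and its length equals the number of terms on the right. Hence these terms are again
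irreducible and pairwise inequivalent, and (\ref{e-latin}) holds for $H$.

There are thus bijections $a:\Gamma\to\Gamma'$ and $b_1,b_2:O\to O'$ with
$Z(g)'=Z^H(a(g))$ and $W_i(\psi)'=W_i^H(b_i(\psi))$. The map $a$ does not depend on $U$.
After replacing $\vartheta_2$ by a conjugate we may assume $a(1)=1$. Comparing
(\ref{e-latin}) for $G$ and $H$ gives $b_1(g\psi)=a(g)b_2(\psi)$. Taking $g=1$ shows that
$b_1=b_2=:b$, so
\[ b(g\psi)=a(g)\,b(\psi). \]
For $U=N$ the orbit $O'$ has $n$ elements, so $\Gamma'$ acts freely on it. Then
$a(gh)b(\psi)=a(g)a(h)b(\psi)$ shows that $a$ is a homomorphism. For general $U$ we obtain
$O'\cong H/a(U)$. Finally, $(Y\otimes\ol Y)^N=\End_N(Y)$ is the permutation representation
$\C[O]$, and likewise for $Y'$. By Lemma \ref{l-normal}, $\C[O]'\cong\C[O']$.
\qed

By a semisimple tensor category we mean a $\C$-linear semisimple monoidal category with
finite dimensional morphism spaces, simple unit and two-sided duals. It may have infinitely
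many simple objects, and no braiding is assumed. It {\it has the fusion rules of $G$} if its
ordered Grothendieck ring is isomorphic to $R(G)$. We fix such an isomorphism and let
$\cC_N\subset\cC$ be the tensor subcategory corresponding to $\wh{G/N}$.

For a fiber functor $\omega$ on $\cC_N$, the algebra $\End(\omega)$ is a Hopf algebra with
representation category $\cC_N$ \cite[Chapter 5]{EGNO}. Its grouplike elements are the tensor
automorphisms of $\omega$. We call $\omega$ {\it classical} if they span $\End(\omega)$. In
that case $\omega$ induces a tensor equivalence $\cC_N\simeq\Rep\Aut^\otimes(\omega)$.

\begin{prop}\label{p-fiber}
Let $\cC$ be a semisimple tensor category with the fusion rules of $G$, and let $N$ be rich.
Then $\cC_N$ admits a classical fiber functor.
\end{prop}

\prf We may assume that $\cC$ is strict. Let $X,Y\in\cC$ be the simple objects corresponding
to $\Ind\,\theta_1$ and $\Ind\,\theta_2$ for a generic pair. Put $n=|G/N|$. For $A\in\cC_N$
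let $d(A)$ be the dimension of the corresponding representation of $G/N$. Then
$X\otimes A\cong X^{\oplus d(A)}$ and $A\otimes Y\cong Y^{\oplus d(A)}$, and $X\otimes Y$ is
multiplicity free of length $n$. For $A\in\cC_N$ put
\[ \omega(A)=\Hom(X,X\otimes A),\qquad \eta(A)=\Hom(Y,A\otimes Y). \]
The evaluation maps $\omega(A)\otimes X\to X\otimes A$ and $\eta(A)\otimes Y\to A\otimes Y$
are isomorphisms. Hence $\omega$ and $\eta$ are fiber functors, with tensor structures
\[ s*t=(s\otimes 1_B)\circ t\in\omega(A\otimes B),\qquad
   u*v=(1_A\otimes v)\circ u\in\eta(A\otimes B), \]
where $s\in\omega(A)$, $t\in\omega(B)$, $u\in\eta(A)$ and $v\in\eta(B)$.

Let $\iota:Z\to X\otimes Y$ be the inclusion of a simple summand. As $Z$ has multiplicity
one, the maps $s\mapsto(s\otimes1_Y)\iota$ and $u\mapsto(1_X\otimes u)\iota$ identify both
$\omega(A)$ and $\eta(A)$ with $\Hom(Z,X\otimes A\otimes Y)$. So the equation
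\[ (s\otimes 1_Y)\,\iota=(1_X\otimes\tau_Z(s))\,\iota \]
defines a natural isomorphism $\tau_Z:\omega\to\eta$. It is monoidal, because
\begin{eqnarray*}
((s*t)\otimes 1_Y)\,\iota&=&(s\otimes 1_B\otimes 1_Y)(1_X\otimes\tau_Z(t))\,\iota\\
&=&(1_X\otimes 1_A\otimes\tau_Z(t))(s\otimes 1_Y)\,\iota
\ =\ \big(1_X\otimes(\tau_Z(s)*\tau_Z(t))\big)\,\iota .
\end{eqnarray*}

We claim that $\tau_Z$ determines $Z$. Consider the map
\[ \bigoplus_{A}\Hom(X,X\otimes A)\otimes\Hom(A\otimes Y,Y)\longrightarrow\End(X\otimes Y),
\qquad s\otimes p\mapsto(1_X\otimes p)(s\otimes 1_Y), \]
where $A$ runs through all simple objects of $\cC$. With $L=X^*\otimes X$, duality identifies
it with the composition map
$\bigoplus_A\Hom(L,A)\otimes\Hom(A\otimes Y,Y)\to\Hom(L\otimes Y,Y)$. This is bijective by
semisimplicity. The terms with $A\in\cC_N$ have total dimension $\sum d(A)^2=n$, so they
already span $\End(X\otimes Y)$. For such $A$, the image of $s\otimes p$ acts on $Z$ by the
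scalar $p\circ\tau_Z(s)\in\End(Y)=\C$. Distinct summands $Z$ are separated by
$\End(X\otimes Y)$, which proves the claim.

Thus $\omega$ has at least $n$ tensor automorphisms. Grouplike elements are linearly
independent, and $\dim\End(\omega)=\sum d(A)^2=n$. So $\omega$ is classical.
\qed

It remains to exhibit rich groups. Let $N^*$ denote the group of one dimensional
representations of $N$.

\begin{defin}
A profinite group $G$ has property {\rm (W)} if for every open normal subgroup $N$ and every
$m\ge1$ there is $\lambda\in N^*$ such that $\prod_{g\in G/N}(g\lambda)^{a_g}\ne1$ for all
non-zero families of integers $(a_g)$ with $|a_g|\le m$.
\end{defin}

\begin{lemma}\label{l-W}
Let $G$ have property {\rm (W)}, and let $N$ be open and normal. For every finite
$E\subset N^*$ there is $\theta\in N^*$ such that $g\theta/\theta\notin E$ for all
$1\ne g\in G/N$. Moreover, $N$ is rich and all open subgroups of $G$ are accessible. In
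particular $G$ is a rich group.
\end{lemma}

\prf For $g\ne1$, the image of the homomorphism $\theta\mapsto g\theta/\theta$ contains
elements of arbitrarily large order. So its kernel has infinite index in $N^*$. A group is
not a finite union of cosets of subgroups of infinite index \cite{Ne}, and the first claim
follows. Given a finite $F\subset\wh N$, let $E$ consist of all conjugates of the one
dimensional constituents of the $\psi_1\otimes\ol{\psi_2}$ with $\psi_i\in F$. The resulting
$\theta$ is generic for $F$.

Now let $U\supset N$, and take $\lambda$ as in (W) with $m=1$. Let $\mu\in U^*$ be the
composite of $\lambda$ with the transfer $U\to N/\ol{[N,N]}$. Then
$\mu|_N=\prod_{u\in U/N}u\lambda$, and the stabilizer of this character in $G$ is $U$. So
$Y=\Ind_U^G\mu$ is irreducible, and $Y|_N$ is multiplicity free with constituents indexed by
$G/U$. As $N$ was arbitrary, $U$ is accessible.
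\qed

We write $G_K$ for the absolute Galois group of a field $K$.

\begin{prop}\label{p-examples}
The following groups have property {\rm (W)}:
\begin{itemize}
\item[\rm(a)] $G_K$ for a Hilbertian field $K$, for instance a number field or any infinite
finitely generated field;
\item[\rm(b)] $G_K$ for a finite extension $K$ of $\Q_p$;
\item[\rm(c)] the profinite completion of a group given by $d$ generators and $r\le d-2$
relations, for instance a free group of finite rank at least two or an orientable surface
group of genus at least two.
\end{itemize}
\end{prop}

\prf Let $N$ be open and normal, and put $\Gamma=G/N$.

(a) Over a Hilbertian field every finite split embedding problem with abelian kernel has a
surjective solution \cite[Section 16.4]{FJ}. So $G\to\Gamma$ lifts to a surjection onto
$(\Z/(m+1))[\Gamma]\rtimes\Gamma$. Take for $\lambda$ a faithful character of one coordinate
of the base group.

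For (b) and (c) it suffices to show that the space $\Hom(N,\Q_\ell)$ of continuous
homomorphisms contains the regular representation of $\Gamma$ for some prime $\ell$. Indeed,
there is then $\lambda_0:N\to\Z_\ell$ with linearly independent conjugates, and we can take
$\lambda=\exp(2\pi i\lambda_0/\ell^k)$ with $k$ large.

(b) Let $N=G_L$. By local class field theory, the maps
$x\mapsto\mathrm{Tr}_{L/\Q_p}(c\log x)$ on $L^\times$, for $c\in L$ and with $\log p=0$, give
a $\Gamma$-equivariant embedding $L\to\Hom(N,\Q_p)$. Now apply the normal basis theorem.

(c) Let $\F$ be a field whose characteristic does not divide $|\Gamma|$. The $\Gamma$-cover
of the presentation complex has the cellular chain complex
$\F[\Gamma]^r\to\F[\Gamma]^d\to\F[\Gamma]$. By semisimplicity, its first homology and
cohomology contain $\F[\Gamma]^{d-r-1}$. Take $\F=\Q_\ell$.
\qed

For the next class of examples we use generic representations of higher dimension.

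\begin{prop}\label{p-curves}
The \'etale fundamental group $G$ of a hyperbolic curve over a number field $k$ is rich.
\end{prop}

\prf The kernel $\Delta$ of $G\to G_k$ is a group of type (c) above. Let $\Delta_0$ be open
in $\Delta$ and normal in $G$. Put $\Gamma_0=\Delta/\Delta_0$ and
$V_\ell=\Hom(\Delta_0,\F_\ell)$. For $\ell\nmid|\Gamma_0|$, both $V_\ell$ and its dual $B$
contain $\F_\ell[\Gamma_0]$, by the proof of (c). So $\Gamma_0$ acts on $B/B^{\Gamma_0}$
faithfully and without non-zero fixed vectors. Replacing $\Delta_0$ by the kernel of
$\Delta_0\to B/B^{\Gamma_0}$, we obtain arbitrarily small $\Delta_0$ for which $\Gamma_0$ has
trivial center. Fix one of them.

The open normal subgroups $N\subset G$ with $N\cap\Delta=\Delta_0$ have intersection
$\Delta_0$. Each defines a covering curve over a finite extension $k_N$ of $k$, with
$N/\Delta_0=G_{k_N}$. If $N$ is small enough among these subgroups, then:
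\begin{itemize}
\item[(i)] the map $N\to N/\Delta_0$ splits;
\item[(ii)] any given open subgroup of $N$ has the same image in $GL(V_\ell)$ as $N$, for all
but finitely many $\ell$.
\end{itemize}
Property (i) holds as soon as the covering curve has a rational point. For (ii) we use the
theorem of Serre and Gajda--Petersen \cite{Se,GP}: after a finite extension of the ground
field, the image of the Galois group in $\prod_\ell GL(H^1_{\rm et}(\,\cdot\,,\Q_\ell))$ is
the product of its projections. An open subgroup of this product contains almost all factors,
which gives (ii).

These $N$ form a neighborhood basis of the identity as $\Delta_0$ varies, so it suffices to
show that they are rich. Let $M\subset N$ be open and normal in $G$. We will find
$\theta\in\wh N$ such that the $(g\theta)|_M$, for $g\in G/N$, are irreducible and pairwise
inequivalent. By Schur's lemma such a $\theta$ is generic for $\wh{N/M}$, and every finite
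subset of $\wh N$ lies in a set of this form.

Choose a large prime $\ell\equiv1\bmod|\Gamma_0|$. The simple $\F_\ell[\Gamma_0]$-modules
$S_i$ are then absolutely simple. As $\ell$ is large, we can pick $0\ne v_i\in S_i$ that is
an eigenvector only for those elements of $\Gamma_0$ that act on $S_i$ as scalars. Embed
$\bigoplus S_i$ in $V_\ell$ and put $\lambda=\sum v_i$. The actions of $N$ and $\Gamma_0$ on
$V_\ell$ commute, since $[N,\Delta]\subset\Delta_0$. Suppose that $g\in\Gamma_0$ and
$g\lambda\in N\lambda$. Then $\lambda$ and $g\lambda$ have the same annihilator in
$\F_\ell[\Gamma_0]$, so every $v_i$ is an eigenvector of $g$. Hence $g$ is central, and
$g=1$.

Regard $\lambda$ as a complex character of $\Delta_0$. By (i) it extends to a one dimensional
representation of its stabilizer in $N$. Let $\theta_0$ be the representation of $N$ induced
from this extension. As $\ell\nmid|N/M|$, distinct elements of $V_\ell$ remain distinct on
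$\Delta_0\cap M$. So the restriction of $\theta_0$ to $\Delta_0\cap M$ is multiplicity free
with constituents $N\lambda$, and these form a single $M$-orbit by (ii). Thus $\theta_0|_M$
is irreducible. By the previous paragraph it is inequivalent to $(g\theta_0)|_M$ for all
$g\in N\Delta\setminus N$.

Finally put $\theta=\theta_0\otimes\mu$ with $\mu\in(G_{k_N})^*$, and note that $N\Delta$
fixes $\mu$. For $g\notin N\Delta$, an equivalence $(g\theta)|_M\cong\theta|_M$ forces
$g\mu/\mu$ to lie in a finite set independent of $\mu$. By Lemma \ref{l-W}, applied to
$G_{k_N}\subset G_k$, we can choose $\mu$ so that this never happens.
\qed


\section{Results}
\begin{theorem}\label{th-group}
Let $G,H$ be compact groups and $\phi:R(G)\to R(H)$ an isomorphism of ordered rings. Then
there is an isomorphism of topological groups
\[ f:G/D(G)\longrightarrow H/D(H) \]
such that $\phi(\C[G/U])\cong\C[H/f(U)]$ for every accessible $U\supset D(G)$. If $G$ is
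rich, then $H\cong G$.
\end{theorem}

\prf By Proposition \ref{p-latin}, applied to $\phi$ and to $\phi^{-1}$, the map
$N\mapsto N'$ is a bijection between the rich subgroups of $G$ and those of $H$. For rich $N$
let $I_N$ be the finite non-empty set of isomorphisms $a$ as in that proposition. Let
$M\supset N$ be rich and $a\in I_N$. Since $M$ is accessible,
$\C[H/a(M)]\cong\C[G/M]'\cong\C[H/M']$. Comparing kernels gives $a(M)=M'$. So $a$ induces an
element of $I_M$.

The sets $I_N$ thus form an inverse system, which is directed by Lemma \ref{l-directed}. Its
limit is non-empty, and any element of the limit is an isomorphism $f$ as required. If $G$ is
rich, then every irreducible representation of $G$ is trivial on some rich subgroup. The same
then holds for $H$, so $D(H)=1$.
\qed

For rich groups the associativity constraint is determined as well.

\begin{theorem}\label{th-cat}
Let $G$ be a rich group. Then every semisimple tensor category with the fusion rules of $G$
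is tensor equivalent to $\Rep G$.
\end{theorem}

\prf Such a category $\cC$ is the directed union of the $\cC_N$ with $N$ rich. The set of
isomorphism classes of classical fiber functors on $\cC_N$ is non-empty by Proposition
\ref{p-fiber}. It is finite, because a fusion category with finitely many simple objects has
only finitely many fiber functors up to isomorphism \cite[Theorem 2.31]{ENO}. For
$N\subset M$, the restriction of a classical $\omega$ from $\cC_N$ to $\cC_M$ is classical,
since $\End(\omega)\to\End(\omega|_{\cC_M})$ is surjective. Passing to the inverse limit, we
find classical fiber functors $\omega_N$ with $\omega_N|_{\cC_M}\cong\omega_M$ whenever
$N\subset M$.

For each such pair there are only finitely many tensor isomorphisms
$\alpha_{MN}:\omega_N|_{\cC_M}\to\omega_M$. Any finite number of the equations
$\alpha_{LM}\circ\alpha_{MN}=\alpha_{LN}$ can be solved simultaneously. To see this, take a
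rich $N_0$ contained in all the subgroups involved, choose isomorphisms
$\beta_N:\omega_{N_0}|_{\cC_N}\to\omega_N$, and put $\alpha_{MN}=\beta_M\beta_N^{-1}$. By
compactness all the equations can be solved at once, so the $\omega_N$ glue to a fiber functor
$\omega$ on $\cC$.

The group $H=\Aut^\otimes(\omega)$ is the inverse limit of the finite groups
$\Aut^\otimes(\omega_N)$ along surjective maps, and $\omega$ induces an equivalence
$\cC\simeq\Rep H$. In particular $R(H)\cong R(G)$ as ordered rings. By Theorem
\ref{th-group}, $H\cong G$.
\qed

For connected groups, every isomorphism of ordered representation rings comes from an
isomorphism of the groups \cite{Ha}. For profinite groups there are additional ones. Each
$u\in\wh\Z^\times$ acts on characters by the Galois conjugation
$(\Psi^u\chi)(x)=\chi(x^u)$. This commutes with $f_*\chi=\chi\circ f^{-1}$ for every
automorphism $f$ of the group. In the cases of main interest, these two operations account
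for everything.

\begin{theorem}\label{th-aut}
Let $G$ have property {\rm (W)}, and suppose that there is a continuous surjection
$\pi:G\to\wh\Z$. Then $(f,u)\mapsto f_*\Psi^u$ is an isomorphism from
$\Out(G)\times\wh\Z^\times$ onto the automorphism group of the ordered ring $R(G)$.
\end{theorem}

\prf Let $\phi$ be an automorphism of the ordered ring $R(G)$. By Theorem \ref{th-group} and
Lemma \ref{l-W}, we may compose $\phi$ with some $f_*$ so that it fixes all permutation
characters. It then preserves $R(G/N)$ for every open normal $N$. In particular it induces an
automorphism of the group $\Q/\Z$ of one dimensional characters that factor through $\pi$.
This automorphism is $\lambda\mapsto\lambda^u$ for some $u\in\wh\Z^\times$.

Let $N$ have index $n$, and let $x\in G$. We show that $\phi(\chi)(x)=\chi(x^u)$ for all
$\chi\in R(G/N)$. Since $\pi(xN)$ is open in $\wh\Z$, we may change $x$ within $xN$ so that
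$\pi(x)=j$ is a positive integer. Put $\lambda=\exp(2\pi i\,\pi(\cdot)/nj)$ and
$M=N\cap\ker\lambda$. Then $\lambda(x)$ is a primitive $n$-th root of unity.

The ring homomorphism $R(G/M)\to\C$, $\chi\mapsto\phi(\chi)(x)$, is evaluation at some
$y\in G/M$. The permutation character of $G/\langle x\rangle M$ is fixed by $\phi$ and is
non-zero at $x$. So it is non-zero at $y$, and we may take $y=x^vM$ for an integer $v$.
Evaluating on $\lambda$ gives $\lambda(x)^u=\lambda(x)^v$, that is, $v\equiv u\bmod n$. Hence
$x^vN=x^uN$, as required. This proves surjectivity.

Now suppose that $f_*\Psi^u$ is the identity. Applying it to $\C[G/N]$ shows that $f(N)=N$
for every open normal $N$. So the same formula defines an automorphism $\beta$ of the ordered
ring $R(N)$, and $\beta(g\theta)=f(g)\beta(\theta)$. As $\beta$ fixes all restrictions from
$G$, it preserves every orbit in $\wh N$. Take a generic pair and write
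$\beta(\theta_i)=h_i\theta_i$. Then
$\beta(\theta_1\otimes g\theta_2)=h_1\theta_1\otimes f(g)h_2\theta_2$ lies in the orbit of
$\theta_1\otimes g\theta_2$. Therefore $f(g)h_2=h_1g$ for all $g\in G/N$. Setting $g=1$ gives
$h_1=h_2$, so $f$ is inner on $G/N$. By compactness $f$ is inner. Then $\Psi^u$ is the
identity, and evaluating it on the characters that factor through $\pi$ gives $u=1$.
\qed

The groups in Proposition \ref{p-examples}(b) and (c) have $\wh\Z$ as a quotient. So does
$G_K$ for a finitely generated field $K$, as one sees from the cyclotomic extensions. Theorem
\ref{th-aut} therefore applies to all these groups with $K$ infinite.

For fields $K,L$ finitely generated over $\Q$, the field isomorphisms $K\to L$ correspond
bijectively to the isomorphisms $G_K\to G_L$ modulo inner automorphisms. This is the
Neukirch--Uchida theorem in the case of number fields \cite{Uc}, \cite[(12.2.1)]{NSW}, and a
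theorem of Pop in general, cf.\ \cite{Sz}. Combining it with Theorems \ref{th-group} and
\ref{th-aut}, we obtain:

\begin{coro}\label{co-fields}
Let $K,L$ be number fields or, more generally, fields finitely generated over $\Q$. Every
isomorphism of ordered rings $R(G_K)\to R(G_L)$ has the form $\Psi^u\circ\sigma_*$ for a
unique field isomorphism $\sigma:K\to L$ and a unique $u\in\wh\Z^\times$. In particular, the
fusion rules of the Artin representations of $K$ determine $K$.
\end{coro}

For example, the only permutations of the irreducible Artin representations of $\Q$ that
preserve all tensor product multiplicities are the Galois conjugations.

By the work of Tamagawa and Mochizuki \cite{Ta,Mo}, two hyperbolic curves over number fields
with isomorphic \'etale fundamental groups are isomorphic as schemes. Proposition
\ref{p-curves} and Theorem \ref{th-group} therefore give:

\begin{coro}
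A hyperbolic curve over a number field is determined, among all such curves and up to
isomorphism of schemes, by the fusion rules of its \'etale fundamental group.
\end{coro}

\begin{rema}
A central element of $G$ acts trivially on every $\wh N$, so $Z(G)\subset D(G)$. Theorem
\ref{th-group} and the theorem of \cite{Mu} thus recover complementary parts of $G$. If
$G/Z(G)$ is rich, the results combine. By \cite{Mu}, a semisimple tensor category with the
fusion rules of $G$ has universal grading group $\wh{Z(G)}$, and its trivial component has
the fusion rules of $G/Z(G)$. By Theorem \ref{th-cat}, this component is equivalent to
$\Rep(G/Z(G))$.
\end{rema}

\begin{rema}
For a finite group one has $D(G)=G$, so Theorem \ref{th-group} says nothing. However, the
construction of $a$ in Proposition \ref{p-latin} needs only three representations in general
position. For $G=(\Z/8)\wr\Gamma$ one can take $\theta_1=\lambda$, $\theta_2=\lambda^2$ and
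$Y=\Ind\,\lambda^4$, where $\lambda$ is a faithful character of one coordinate of the base
group. So the multiplication table of any finite group $\Gamma$ appears, through
(\ref{e-latin}), in the fusion rules of $(\Z/8)\wr\Gamma$.
\end{rema}

\begin{rema}
We do not characterize all compact groups that are determined by their fusion rules. In
particular, our criteria do not apply to $SL_n(\Z_p)$, whose open subgroups have finite
abelianizations. We do not know whether the conclusions of Theorems \ref{th-group} and
\ref{th-cat} for rich groups also hold for this group.
\end{rema}


\end{document}
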